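\documentclass[twoside,onecolumn]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{cite,amsmath,amsfonts,amssymb,amsthm,enumitem}
\newcommand{\poly}{{\rm poly}}
\newcommand{\ed}{{\rm ed}}
\renewcommand{\a}{\boldsymbol{a}}
\renewcommand{\c}{\boldsymbol{c}}
\renewcommand{\u}{\bold symbol{u}}
\renewcommand{\u}{\boldsymbol{u}}
\renewcommand{\v}{\boldsymbol{v}}
\newcommand{\e}{\boldsymbol{e}}
\newcommand{\x}{\boldsymbol{x}}
\newcommand{\y}{\boldsymbol{y}}
\newcommand{\z}{\boldsymbol{z}}
\newcommand{\om}{\boldsymbol{\omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Efficient Capacity-Achieving Codes\\ Correcting Adversarial Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

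\begin{document}
\maketitle

\begin{abstract}
We study efficient codes against an adversary who sees the codeword and deletes any $\delta$ fraction of its bits. For every $\delta<1/2$, we present explicit codes of length $N$ that use a secret key, have rate $1-h(\delta)-\eps$, and are encoded and decoded in time $N\cdot\poly(\log N/\eps)$ as soon as $N\ge\poly(1/\eps)$. This rate is optimal, so the codes approach the capacity of a deletion channel with a polynomial gap. More generally, $\delta k$ deletions localized in a window of length $k$ are corrected with redundancy $\log(N/k)+(h(\delta)+\eps)k$. The construction is a black-box reduction from worst-case deletions to random substitutions at essentially the same noise rate. The key can be removed if the deletion pattern does not depend on the codeword, and also, with list decoding, if the adversary is a circuit of fixed polynomial size. The same method gives polynomial-time capacity-achieving keyed codes for adversarial edit errors.
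\end{abstract}

\section{Introduction}
A deletion removes a symbol from a string and leaves no trace of its position. Deletions occur in DNA-based storage and in file synchronization. The main goal in coding for these errors is to attain the optimal redundancy with fast encoding and decoding.

Levenshtein~\cite{L66} showed that the optimal redundancy for a constant number $t$ of deletions lies between about $t\log N$ and $2t\log N$. Polynomial-time codes now attain $2t\log N+\mathcal{O}(1)$~\cite{GSY}, and codes with leading term $(2t-1)\log N$ are known to exist~\cite{EG}. Optimal efficient codes are available when the errors are localized. Bitar, Kas Hanna, Polyanskii and Vorobyev~\cite{BKPV} correct deletions in one window of length $k=\mathcal{O}(n/\log^2n)$ with redundancy $\log n+\mathcal{O}(k\log^2(k\log n))$, where $n$ is the message length. This is asymptotically optimal for $k=o(\log n/(\log\log n)^2)$. They ask for an extension to edit errors; see~\cite{YG} for constant $k$. Codes for localized deletions that allow a small probability of failure were given in~\cite{GC}.

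Much less is known when a constant fraction $\delta$ of the bits is deleted. The document exchange protocols of~\cite{CJLW,H19} give efficient zero-error codes of rate $1-\mathcal{O}(\delta\log^2(1/\delta))$, and the randomized protocol of~\cite{H19} has sketch size $\mathcal{O}(\delta N\log(1/\delta))$. These results concern small $\delta$ and do not determine the constant. Random codes of rate close to $1-h(\delta)$, where $h$ is the binary entropy function, are list decodable from $\delta N$ deletions~\cite{GW}, but no efficient decoder is known for them. Con, Doron and Ribeiro~\cite{CDR} showed that their redundancy is optimal to first order as $\delta\to0$. For \emph{oblivious} deletions, whose positions do not depend on the codeword, Guruswami and Li~\cite{GL} proved that codes of positive rate exist. For independent random deletions, the rate $1-h(\delta)$ is classical~\cite{G61,DG}, and efficient capacity-achieving codes are known~\cite{TPFV,PLW}. Those codes rely on the statistics of the channel.

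For substitutions, a little randomness makes worst-case errors as easy as random ones. Lipton~\cite{Lip} permutes and masks a codeword with a secret key, so that any good code for the binary symmetric channel (BSC) withstands an adversary; see also~\cite{Smi}. Guruswami and Smith~\cite{GS} removed the key for oblivious adversaries and, with list decoding, for computationally bounded ones. This approach does not apply to deletions, because the receiver cannot undo a permutation or a mask without knowing which bits are missing.

The main contribution of this paper is a reduction that plays the same role for deletions. It turns a linear code for the BSC with crossover probability $\delta$ into a keyed code for $\delta N$ adversarial deletions with almost the same rate. With polar codes, we obtain rate $1-h(\delta)-\eps$ at length $\poly(1/\eps)$ and in near-linear time, for every $\delta<1/2$. A matching converse shows that this rate cannot be improved. To our knowledge, no published polynomial-time code approaches it, even against oblivious deletions and even with a key. We also treat localized deletions, remove the key for restricted adversaries, and achieve capacity for edit errors. Our codes are randomized and fail with a small probability. We do not improve the bounds for zero-error codes.

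The reduction combines three known ideas with Lipton's mask. Greedy matching is the usual tool for counting supersequences~\cite{DG}; we use it as a predictor of the next bit. Regret matching~\cite{HM} comes from online learning; we use it in place of synchronization markers. Successive decoding of interleaved codes comes from channels with intersymbol interference~\cite{PSS}; we give the interleaver secret offsets.

Section~\ref{sec2} contains the notation and the known results that we use. Section~\ref{sec3} states our theorems and presents the construction. Section~\ref{sec4} lists open problems.

\section{Preliminaries}\label{sec2}
Logarithms are to the base two, strings are binary and written in bold, and $|\x|$ is the length of $\x$. We write $\y_{(i,j]}$ for $(y_{i+1},\ldots,y_j)$. By $\mathcal{B}_{k,t}(\x)$ we denote the set of strings obtained from $\x$ by deleting at most $t$ bits that all lie in one window of length $k$. For $k=|\x|$ the deletions are unrestricted.

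\begin{definition}
A \emph{keyed code} consists of a random key $K$, an encoder $\mathrm{Enc}_K:\{0,1\}^n\to\{0,1\}^N$ and a possibly randomized decoder $\mathrm{Dec}_K$. It \emph{corrects $t$ deletions localized in a window of length $k$ with error probability $\eta$} if
$$
\Pr\big[\mathrm{Dec}_K(A(\mathrm{Enc}_K(\u)))\ne\u\big]\le\eta
$$
for every message $\u$ and every function $A$ such that $A(\x)\in\mathcal{B}_{k,t}(\x)$ for all $\x$. Its rate is $n/N$ and its redundancy is $N-n$.
\end{definition}

Thus, the adversary $A$ knows the code, the message and the whole codeword, and has unlimited computing power. Only the key is hidden. Codes correcting $t$ \emph{edits} are defined in the same way by the condition $\ed(\x,A(\x))\le t$, where $\ed$ is the least number of insertions, deletions and substitutions that turn one string into the other.

\begin{definition}\label{def:edit}
For an integer $s\ge1$ and a real $\lambda\ge0$, let
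$$
v_s(\lambda):=\min_P\max_{\y}\sum_{\z\in\{0,1\}^s}P(\z)2^{-\lambda\,\ed(\z,\y)},
$$
where $P$ ranges over the distributions on $\{0,1\}^s$ and $\y$ over all strings. It suffices to consider $|\y|\le2s$, since a longer string is farther from every $\z$ than the empty string is. Define
$$
C_s(\delta):=\sup_{\lambda\ge0}\Big(-\frac1s\log v_s(\lambda)-\lambda\delta\Big),\qquad C_{\text{edit}}(\delta):=\inf_sC_s(\delta).
$$
\end{definition}

We use the following result on polar codes.

\begin{lemma}[Guruswami and Xia~\cite{GX}]\label{lem:polar}
There is an absolute constant $\mu$ such that for every $\delta\in(0,1/2)$ there is a constant $a_\delta$ with the following property. For every $\theta>0$ and every power of two $L\ge a_\delta\theta^{-\mu}$, one can construct in deterministic time $\poly(L)$ a binary linear code of length $L$ and rate at least $1-h(\delta)-\theta$. The code has a $\poly(L)$-time decoder whose error probability on $\mathrm{BSC}(\delta)$ is at most $2^{-L^{0.49}}$.
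\end{lemma}

\section{Code construction}\label{sec3}
The following theorem is the main result.

\begin{theorem}\label{th:main}
There is an absolute constant $c$ such that for every $\delta\in(0,1/2)$ there is a constant $c_\delta$ with the following property. For all $\eps,\eta\in(0,1/2)$ and all integers
$$
N\ge k\ge c_\delta\big(\log(k/\eta)/\eps\big)^c,
$$
there is an explicit keyed code of length $N$ that corrects $\lfloor\delta k\rfloor$ deletions localized in a window of length $k$ with error probability $\eta$. The key has $\mathcal{O}(N)$ bits, the encoding and decoding complexity is $N\cdot\poly(\log(N/\eta)/\eps)$, and
$$
N-n\le\log(N/k)+(h(\delta)+\eps)k .
$$
\end{theorem}

The next two theorems remove the key and extend the error model.

\begin{theorem}\label{th:nokey}
Fix $\delta\in(0,1/2)$ and an integer $\kappa\ge1$. For $N\ge\poly(1/\eps)$, a randomized $\poly(N)$-time algorithm outputs, with probability $1-\mathcal{O}(1/N)$, a public code of rate at least $1-h(\delta)-\eps$. Its encoder uses $\mathcal{O}(\log N)$ private random bits, encoding and decoding take time $\poly(N)$, and the following hold for every message.
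\begin{enumerate}
\item For every fixed set of at most $\delta N$ deleted positions, the decoder recovers the message with probability $1-\mathcal{O}(1/N)$.
\item For every adversary that makes at most $\delta N$ deletions and is computed by a circuit of size $N^\kappa$, the decoder outputs a list of size $\poly(N)$ that contains the message with probability $1-\mathcal{O}(1/N)$. If the decoder is given the encoder's random bits, the list has size one.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:edit}
Fix $\delta\in(0,1)$ and $\eps>0$. There is a sequence of keyed codes with $N\to\infty$ and rate at least $C_{\text{edit}}(\delta)-\eps$ that correct $\lfloor\delta N\rfloor$ edits with error probability $1/N$ and are encoded and decoded in time $\poly(N)$. Every sequence of keyed codes of rate at least $C_{\text{edit}}(\delta)+\eps$ has error probability tending to $1$.
\end{theorem}

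We make several comments on these statements.
\begin{itemize}[leftmargin=*]
\item By Proposition~\ref{pr:converse}, every keyed code with $\eta\le1/2$ has redundancy at least $h(\delta)k-\mathcal{O}(\log k)$. Hence, Theorem~\ref{th:main} is asymptotically optimal for every window length $k=\omega(\log N)$.
\item For $k=N$, the capacity of keyed codes is $1-h(\delta)$, and Theorem~\ref{th:main} comes within $\eps$ of it with length and complexity polynomial in $1/\eps$. The degrees of the polynomials in Theorem~\ref{th:nokey} are also independent of $\eps$. In Theorem~\ref{th:edit}, the degree depends on $\eps$.
\item The rate in the second part of Theorem~\ref{th:nokey} is optimal for $\kappa\ge2$. We do not claim optimality for oblivious deletions.
\item The codes of~\cite{BKPV} have zero error, allow up to $k$ deletions, and are optimal for short windows. Our codes need a key, but have the exact constant in front of $k$ and allow windows up to the full length.
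\end{itemize}

The construction has three components. Section~\ref{sec:predict} shows that a receiver who knows the preceding bits of the codeword can guess the next bit, making about one mistake per deletion. Section~\ref{sec:mistakes} shows how to correct such mistakes if they are placed at random. Section~\ref{sec:layers} arranges the bits in secret layers, so that the preceding bits are always known and every layer receives an average share of the mistakes. The remaining subsections prove the converse and Theorems~\ref{th:nokey} and~\ref{th:edit}.

\subsection{Predicting the next bit}\label{sec:predict}
\begin{lemma}\label{lem:predict}
Let $\y$ be obtained by deletions from a string of length $Z$. Consider a substring of $\ell$ bits of the original string, of which $d$ were deleted. Let $\sigma\ge1$ be an integer and $J:=\lceil Z/\sigma\rceil+1$. There is a randomized algorithm that is given $\y$, $Z$ and $\sigma$, reads the substring from left to right, and guesses each bit before reading it. It uses $\mathcal{O}(J)$ operations per bit, and its expected number of mistakes is at most
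$$
d+\sigma-1+\sqrt{J\ell}.
$$
\end{lemma}
\begin{proof}
Extend $\y$ by zeros. For each $j\in\{0,\sigma,\ldots,(J-1)\sigma\}$, \emph{expert} $j$ keeps a pointer $p$, initially equal to $j$. It guesses $y_{p+1}$ and increases $p$ by one if the guess is correct.

Let the surviving bits of the substring be $\y_{(p_0,p_0+\ell-d]}$. Consider the expert with the smallest $j\ge p_0$, and let $p(i)$ be its pointer after $i$ bits. Let $p^*(i)$ be $p_0$ plus the number of survivors among the first $i$ bits. We claim that $p(i)\ge p^*(i)$. This holds for $i=0$. In the induction step, the only nontrivial case is that $p(i-1)=p^*(i-1)$ and bit $i$ survives. Then this bit equals $y_{p(i-1)+1}$, so the pointer advances. Therefore, this expert makes $p(\ell)-j\ge\ell-d-(\sigma-1)$ correct guesses.

To compete with this unknown expert, we use regret matching~\cite{HM}. Let $R_j$ be the number of mistakes of the algorithm so far minus that of expert $j$, and let $R_j^+:=\max(R_j,0)$. The algorithm follows expert $j$ with probability proportional to $R_j^+$, and follows expert $0$ if all $R_j^+$ vanish. Let $\Delta_j\in\{-1,0,1\}$ be the next increment of $R_j$. By the choice of the probabilities, $\sum_jR_j^+\Delta_j$ has conditional expectation zero. Since
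$$
\big((R_j+\Delta_j)^+\big)^2\le(R_j^+)^2+2R_j^+\Delta_j+1,
$$
the expectation of $\sum_j(R_j^+)^2$ grows by at most $J$ in each step. At the end, $\mathbb{E}R_j\le\sqrt{J\ell}$ for every $j$.
\end{proof}

\subsection{Correcting the mistakes}\label{sec:mistakes}
The number of mistakes will be bounded but unknown. The next lemma shows that a code for the BSC handles this situation.

\begin{lemma}\label{lem:weight}
Let $H$ be a parity-check matrix of a linear code of length $L$ that has a $\poly(L)$-time decoder with error probability at most $\xi$ on $\mathrm{BSC}(\delta)$. There is a randomized $\poly(L)$-time algorithm with the following property. For every $w\le\delta L$, if $\e$ is uniform among the vectors of weight $w$, then the algorithm recovers $\e$ from $H\e$ with probability at least $1-3(L+1)\xi$.
\end{lemma}
\begin{proof}
For each $p\in\{0,1/L,\ldots,\lfloor\delta L\rfloor/L\}$, we do the following. Choose a uniform vector with the given syndrome. It equals $\c+\e$, where $\c$ is a uniform codeword independent of $\e$. Flip each of its bits with probability $(\delta-p)/(1-2p)$, decode the result to $\hat\c$, and record the candidate $(\c+\e)+\hat\c$. Finally, output a lightest candidate with the given syndrome, or zero if there is none.

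Let $p=w/L$, and suppose first that the entries of $\e$ are independent $\mathrm{Bernoulli}(p)$ variables. In the run with this $p$, the total noise is that of $\mathrm{BSC}(\delta)$. So this run returns $\e$ with probability at least $1-\xi$.

Choose a most likely vector in every coset. No rule based on the syndrome is better than returning this vector, so the remaining vectors have total probability at most $\xi$. If the chosen vector is not the unique lightest one in its coset, then another vector of the coset is equally likely. Hence, $\e$ fails to be the unique lightest vector of its coset with probability at most $2\xi$, and the algorithm fails with probability at most $3\xi$.

The most likely weight of $\e$ is $w$, so it has probability at least $1/(L+1)$. Conditioning on this weight proves the lemma.
\end{proof}

\subsection{Arranging the bits in layers}\label{sec:layers}
We now prove Theorem~\ref{th:main}. We may assume that the stated bound on the redundancy is less than $N$.

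\emph{Parameters:} Let $\theta:=1/\lceil10/\eps\rceil\le1/20$ and $\alpha:=\delta\theta/4$. Let $L$ be the least power of two that is at least $a(\log(k/\eta)/\theta)^{\max(\mu,3)}$. For a large enough $a=a(\delta)$, Lemma~\ref{lem:polar} gives a parity-check matrix $H$ with $L$ columns and at most $(h(\delta)+\theta)L$ rows, and
\begin{equation}\label{eq:L}
k\Big(e^{-\delta^2\theta^2L/2}+3(L+1)2^{-L^{0.49}}\Big)\le\eta/3 .
\end{equation}
Define
$$
B:=\lfloor(1-\theta)L\rfloor,\qquad \ell:=\Big\lceil\frac{\theta k}{B-1}\Big\rceil,\qquad m:=\ell/\theta,\qquad Z:=Bm,\qquad\sigma:=\lceil\alpha\ell\rceil .
$$
The number of experts in Lemma~\ref{lem:predict} is then $J\le B/(\theta\alpha)+2$. If $c$ and $c_\delta$ are large enough, the assumption on $k$ gives
\begin{equation}\label{eq:par}
k\le(B-1)m,\qquad Z\le(1+\theta)k,\qquad J\le\alpha^2\ell,\qquad\log(18B/\eta)\le\theta k .
\end{equation}
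Finally, let $G:=\max(B,\lceil N/m\rceil)\le3BN/k$ and $\nu:=\lceil\log(3G/\eta)\rceil$.

The key consists of the following independent uniform objects:
\begin{itemize}[leftmargin=*]
\item offsets $r_b\in\Z_m$ for $b\in\Z_B$;
\item an injection $\pi$ from $\Z_B$ to the column indices of $H$, which selects a matrix $H_\pi$ with $B$ columns;
\item a binary $\nu\times N$ Toeplitz matrix $M$, so that $M\x$ is uniform for every fixed $\x\ne\mathbf{0}$;
\item a mask $\a\in\{0,1\}^N$.
\end{itemize}
Altogether, this takes $\mathcal{O}(N)$ bits.

\emph{Encoding:} We first define a linear sketch of a string $\x\in\F_2^N$. Pad $\x$ with zeros to length $Gm$ and cut it into \emph{blocks} $\x^{0},\ldots,\x^{G-1}$ of length $m$, with coordinates indexed by $\Z_m$. Cut each block into $1/\theta$ \emph{segments} of length $\ell$. For $\tau=0,\ldots,m-1$, \emph{layer} $\tau$ contains one bit of every block, namely, the bit $r_b+\tau$ of each block whose index is congruent to $b$ modulo $B$. Define $\v_\tau(\x)\in\F_2^B$ by
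$$
\v_\tau(\x)_b:=\sum_{\beta\equiv b\ (\mathrm{mod}\ B)}x^{\beta}_{r_b+\tau}.
$$
Adding up blocks that cannot meet the same window is analogous to the even and odd sums of~\cite{BKPV}. The sketch is
$$
S\x:=\big(\v_0(\x),\ldots,\v_{\ell-1}(\x),\ H_\pi\v_\ell(\x),\ldots,H_\pi\v_{m-1}(\x),\ M\x\big).
$$
Let $\rho$ be its length and $n:=N-\rho$. Let $E$ be a systematic linear injection of $\F_2^n$ into the kernel of $S$, chosen without using $\a$. The codeword of $\u$ is
$$
\x:=\a+E(\u).
$$
The decoder knows $S\x$, because it equals $S\a$.

\emph{Redundancy:} We have $L\le(1+3\theta)B$ and $\ell B=\theta Z$. By~\eqref{eq:par},
$$
\rho\le Z\big(\theta+(h(\delta)+\theta)(1+3\theta)\big)+\nu\le(h(\delta)+7\theta)k+\log(N/k)+\theta k,
$$
which is within the claimed bound.

\emph{Decoding strategy:} Append $Gm-N$ zeros to the received string $\y$. We call $B$ consecutive blocks a \emph{zone}. By~\eqref{eq:par}, some zone contains all deletions. The decoder tries every zone as follows.
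\begin{enumerate}
\item Read the blocks before the zone from the beginning of $\y$ and the blocks after the zone from the end of $\y$. Let $\y'$ be the rest of $\y$. Subtract the contribution of these blocks from the sketch. The zone contains one block from each class modulo $B$, so $\v_\tau$ now consists of the $B$ bits of the zone that lie in layer $\tau$.
\item Read layers $0,\ldots,\ell-1$ from the sketch.
\item For $\tau=\ell,\ldots,m-1$, guess the $B$ bits of layer $\tau$ by the algorithm of Lemma~\ref{lem:predict} with input $\y'$, using an independent copy of it in each segment. Compute the syndrome of the mistakes from the guesses and $H_\pi\v_\tau$. Find the mistakes by Lemma~\ref{lem:weight} and correct them.
\item Take the first $N$ bits of the result as the \emph{candidate} $\hat\x$ of this zone, and test whether $M\hat\x=M\a$.
\end{enumerate}
If some candidate passes the test, the decoder \emph{accepts} and reads the message from $\hat\x+\a$ for the first such candidate. Otherwise, it rejects.

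Step 3 is well defined. A bit of layer $\tau\ge\ell$ is preceded in its segment by $j<\ell$ bits. They belong to layers $\tau-1,\ldots,\tau-j$, which have already been decoded.

\emph{Correctness:} For every value of $(r,\pi,M)$, the codeword $\x$ is uniform. Hence, the pair $(\x,\y)$ is independent of $(r,\pi,M)$. We fix this pair, a deletion pattern that produces it, and a zone containing the pattern.

Imagine running the predictor on the true content of every segment of this zone, with the coins of the decoder. Let $e_b(i)$ indicate a mistake at coordinate $i$ of the block of class $b$. These variables depend only on $\x$, $\y$ and the coins used in that block. In particular, they are independent of $r$ and $\pi$. By~\eqref{eq:par}, we have $\sigma-1+\sqrt{J\ell}\le2\alpha\ell$. Summing the bound of Lemma~\ref{lem:predict} over the segments gives
$$
\mathbb{E}\sum_{b,i}e_b(i)\le\delta k+2\alpha Z\le(\delta+2\alpha)Bm .
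$$
Fix a layer $\tau$. The variables $e_b(r_b+\tau)$, $b\in\Z_B$, are independent. Since each $r_b+\tau$ is uniform, their sum has expectation at most
$$
(\delta+2\alpha)B\le\delta(1-\theta)L+2\alpha L=\delta L-\delta\theta L/2 .
$$
By Hoeffding's inequality, the sum exceeds $\delta L$ with probability at most $e^{-\delta^2\theta^2L/2}$. Given these variables, $\pi$ turns them into a uniform vector of length $L$ and of the same weight, so Lemma~\ref{lem:weight} applies.

As long as all earlier layers are decoded correctly, the actual mistakes in layer $\tau$ are exactly the variables $e_b(r_b+\tau)$. There are $m\le k$ layers. By~\eqref{eq:L}, the candidate of this zone equals $\x$ except with probability $\eta/3$.

Given $(\x,\y)$, the candidates of all zones are independent of $M$. So a candidate different from $\x$ passes the test with probability at most $G2^{-\nu}\le\eta/3$. The remaining $\eta/3$ covers the error from simulating each random choice with $\mathcal{O}(\log(N/\eta))$ fair bits.

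\emph{Complexity:} Processing one zone takes $\mathcal{O}(ZJ+Z\nu)+m\cdot\poly(L)$ operations. Moving to the next zone adds one block to the known prefix and removes one from the known suffix, so the subtraction in Step 1 is updated within the same time. There are at most $3BN/k$ zones.

Up to the order of its columns, the matrix of $S$ is block diagonal, with one block of at most $L$ rows per layer, plus $\nu$ further rows. We apply Gaussian elimination to each block, clear the pivot columns from the $\nu$ further rows, and then apply elimination to those rows. This takes $\mathcal{O}(N(L+\nu)^2)$ operations. The map $E$ puts $\u$ in $n$ of the free coordinates, puts zeros in the other free coordinates, and finds the pivot coordinates by back substitution. The total time is $N\cdot\poly(\log(N/\eta)/\eps)$. This proves Theorem~\ref{th:main}.

We note that the correctness proof applies to an arbitrary fixed pair $(\x,\y)$. Thus, $S\x$ is also a public-coin document exchange sketch for deletions, with the same size and complexity.

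\subsection{Optimality of the redundancy}\label{sec:converse}
The adversary will map all strings into a small set. We find this set by a weighting argument. For $t=1$, weights of this kind were used by Kulkarni and Kiyavash~\cite{KK}. The scan in the proof is related to Bj\"orner's normal embeddings~\cite{Bj}.

\begin{lemma}\label{lem:cover}
For $1\le t<k$, there is a set $Y\subseteq\{0,1\}^{k-t}$ of size at most $(k+1)^22^k/\binom kt$ such that every $\x\in\{0,1\}^k$ has a subsequence in $Y$.
\end{lemma}
\begin{proof}
For $\y\in\{0,1\}^{k-t}$, let $r(\y)$ be the number of indices $i$ with $y_i\ne y_{i-1}$, where $y_0:=0$. Give $\y$ the weight $1/\binom{r(\y)+t-1}{t}$ if $r(\y)\ge1$, and give $\mathbf{0}^{k-t}$ the weight $1$. The total weight $W$ satisfies
$$
1\le W\le(t+1)\sum_{r\ge0}\frac{\binom{k-t}{r}}{\binom{r+t}{t}}=(t+1)\sum_{r\ge0}\frac{\binom{k}{r+t}}{\binom kt}\le\frac{(t+1)2^k}{\binom kt}.
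$$
We claim that the subsequences of length $k-t$ of any $\x$ have total weight at least $1$. The lemma follows from this claim. Indeed, $\lceil kW\rceil$ independent samples drawn in proportion to the weights miss the subsequences of a given $\x$ with probability at most $e^{-k}<2^{-k}$.

If $\x$ has at most $t$ ones, it contains $\mathbf{0}^{k-t}$ and the claim holds. So assume that $\x$ has more than $t$ ones. Scan $\x$ from left to right, remembering the last kept bit, which is initially $0$. A bit equal to the last kept bit is always kept. At any other bit, we decide to keep it ($\mathsf K$) or to delete it ($\mathsf D$). A complete scan with $t$ decisions $\mathsf D$ and $r$ decisions $\mathsf K$ produces a string $\y$ of length $k-t$ with $r(\y)=r$. Every deleted bit differs from the last kept bit, so the kept positions form the rightmost embedding of $\y$ in $\x$. Hence, different scans produce different strings.

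Call a word $\om$ over $\{\mathsf K,\mathsf D\}$ \emph{open} if the scan can make these decisions and then meets a further one. Associate with $\om$ the binary string of length $|\om|+1$ that starts with $1$, repeats its last bit for each $\mathsf D$, and flips it for each $\mathsf K$. The decisions take place along the leftmost embedding of this string in $\x$. So $\om$ is open if and only if this string is a subsequence of $\x$. In particular, removing a $\mathsf D$ from an open word leaves it open.

Let $p(i,j)$ be the fraction of open words among the words with $i$ letters $\mathsf D$ and $j$ letters $\mathsf K$. Removing a uniformly chosen $\mathsf D$ from a uniform word gives a uniform word, so $p(t-1,r)\ge p(t,r)$. A complete scan is an open word followed by one letter, such that the result is not open. For $r\ge1$, the number of complete scans with $t$ letters $\mathsf D$ and $r$ letters $\mathsf K$ is therefore
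$$
\binom{t+r-1}{t}p(t,r-1)+\binom{t+r-1}{t-1}p(t-1,r)-\binom{t+r}{t}p(t,r)\ \ge\ \binom{t+r-1}{t}\big(p(t,r-1)-p(t,r)\big).
$$
We have $p(t,0)=1$, and $p(t,r)=0$ for large $r$. Multiplying by the weights and summing over $r$ proves the claim.
\end{proof}

\begin{proposition}\label{pr:converse}
Suppose that a keyed code corrects $t$ deletions localized in a window of length $k$ with error probability $\eta$, where $1\le t<k$ and the decoder may output a list of $\Lambda$ messages. Then
$$
N-n\ge\log\binom kt-2\log(k+1)-\log\frac{\Lambda}{1-\eta}.
$$
\end{proposition}
\begin{proof}
The adversary replaces the first $k$ bits by a subsequence that lies in $Y$. At most $2^{N-k}|Y|$ strings can then be received. For each value of the key and of the decoder's coins, at most $\Lambda2^{N-k}|Y|$ messages appear in some list. Averaging over the messages gives $(1-\eta)2^n\le\Lambda2^{N-k}|Y|$.
\end{proof}

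The adversary can also apply Lemma~\ref{lem:cover} by table lookup to consecutive pieces of a large constant length. The same counting then shows that circuits of linear size already exclude every rate above $1-h(\delta)$, even with lists of polynomial size.

\subsection{Removing the key}\label{sec:nokey}
We prove Theorem~\ref{th:nokey}. Replacing the key by a small random table follows Ahlswede~\cite{Ahl}, and exposing the table in order follows Csisz\'ar and Narayan~\cite{CN}. Let $T:=N^{\kappa+4}$, and take the code of Section~\ref{sec:layers} with $k=N$ and $\eta:=T^{-2}N^{-3}$. We regard the decoder's coins as part of the key.

\begin{lemma}\label{lem:reject}
Every fixed string $\y$ is accepted with probability at most $\eta$ over the key.
\end{lemma}
\begin{proof}
A candidate $\hat\x$ does not depend on $M$, and it depends on $\a$ only through $\rho-\nu$ linear functions. So $\hat\x=\a$ with probability at most $2^{-(N-\rho+\nu)}\le2^{-\nu}$. If $\hat\x\ne\a$, it passes the test with probability $2^{-\nu}$. The total is at most $2G2^{-\nu}\le\eta$.
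\end{proof}

\emph{Encoding:} The construction draws independent keys $K_1,\ldots,K_T$ and publishes them. The encoder picks a uniform index $i$ and sends $\mathrm{Enc}_{K_i}(\u)$.

\emph{Decoding strategy:} The decoder tries all $T$ keys and outputs the messages of those that accept.

\emph{Correctness:} There are $2^{\mathcal{O}(N^\kappa\log N)}$ pairs $(\u,A)$ in which $A$ is an admissible circuit of size $N^\kappa$ or a fixed deletion pattern. For each pair, the keys fail independently with probability at most $\eta$. By Hoeffding's inequality, more than $2T/N$ of them fail with probability $\exp(-\Omega(N^{\kappa+2}))$. A union bound over the pairs proves the second part of the theorem.

For the first part, we must also show that the wrong keys reject. Call a key \emph{good} if, for every $d\le\delta N$, it accepts at most a fraction $1/(TN)$ of the strings of length $N-d$. By Lemma~\ref{lem:reject} and Markov's inequality, all $T$ keys are good except with probability $T\cdot N\cdot\eta TN=1/N$.

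Fix a message and a deletion pattern, and let $\y_i$ be the string received when $K_i$ is used. Because of the mask, $\y_i$ is uniform, and it is independent of the other keys. Given $K_1,\ldots,K_{i-1}$, the probability that a good key among them accepts $\y_i$ is at most $1/N$. By the Azuma--Hoeffding inequality, this happens for more than $2T/N$ indices $i$ with probability $\exp(-\Omega(N^{\kappa+2}))$. Exposing the keys in reverse order gives the same bound for the keys after $K_i$.

We take a union bound over the messages and patterns. With probability $1-\mathcal{O}(1/N)$ over the table, for each message and pattern and for all but $6T/N$ indices $i$, the key $K_i$ decodes correctly and every other key rejects. This proves Theorem~\ref{th:nokey}.

\subsection{Correcting edit errors}\label{sec:edit}
We prove Theorem~\ref{th:edit}. We call strings of length $s$ \emph{symbols}, and we keep the blocks, segments and layers of Section~\ref{sec:layers}, now made of symbols. The guesses are replaced by likelihood ratios.

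\emph{Parameters:} Choose $s$ with $(\log(s+1)+8)/s\le\eps/2$. By continuity, we can choose $\lambda\ge0$ such that $2^{-\lambda}$ is rational and $-\log v_s(\lambda)-\lambda\delta s\ge sC_s(\delta)-1$. We can also choose a distribution $P$ with dyadic probabilities such that
$$
V:=\max_{\y}\sum_{\z}P(\z)2^{-\lambda\,\ed(\z,\y)}\le2v_s(\lambda).
$$
Then
$$
\gamma:=-\log V-\lambda\delta s-\log(s+1)-4\ \ge\ sC_s(\delta)-\log(s+1)-6 .
$$
We may assume that $\gamma>2$, since otherwise $C_{\text{edit}}(\delta)<\eps$. Let $\ell\to\infty$, $m:=\ell^2$, $B:=\lceil c'\log\ell\rceil$ for a large constant $c'$, and $N:=sBm$. A codeword has $B$ blocks of $m$ symbols, and a segment has $\ell$ symbols.

\emph{Encoding:} The key contains the offsets $r_b$. For each layer, it also contains a codebook of $2^{\lfloor B(\gamma-2)\rfloor}$ words of $B$ symbols, with all symbols drawn independently from $P$. Each of the first $\ell$ layers carries the first word of its codebook. In every other layer, the word is selected by the message. The rate tends to $(\gamma-2)/s\ge C_{\text{edit}}(\delta)-\eps/2$.

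\emph{Decoding strategy:} Let $\varphi(j):=\frac1{s+1}\big(\frac s{s+1}\big)^j$ for $j\ge0$. For the first $i$ symbols of a segment, define
$$
W_i(\z_1,\ldots,\z_i):=\frac1{|\y|+1}\sum_{0\le j_0\le\cdots\le j_i\le|\y|}\ \prod_{g=1}^{i}\frac{\varphi(j_g-j_{g-1})}{V}\,2^{-\lambda\,\ed(\z_g,\y_{(j_{g-1},j_g]})},
$$
so that $W_0=1$. Given the decoded symbols $\z_1,\ldots,\z_{i-1}$, the \emph{score} of a possible next symbol $\z$ is
$$
f(\z):=W_i(\z_1,\ldots,\z_{i-1},\z)\big/W_{i-1}(\z_1,\ldots,\z_{i-1}).
$$
For $\tau=\ell,\ldots,m-1$, the decoder picks the word of the codebook that maximizes the product of its $B$ scores.

\emph{Correctness:} The definition of $V$ and the identity $\sum_j\varphi(j)=1$ give
\begin{equation}\label{eq:score}
\sum_{\z}P(\z)f(\z)\le1,\qquad\varphi(0)2^{-\lambda s}/V\le f(\z)\le1/V,
\end{equation}
where the lower bound comes from the terms with $j_i=j_{i-1}$.

For every value of the offsets, the symbols of $\x$ are independent with distribution $P$. Hence, the pair $(\x,\y)$, the offsets and the unused codebook words are mutually independent. Fix $(\x,\y)$. An optimal alignment cuts $\y$ into $Bm$ consecutive pieces, one for each symbol of $\x$. The edit distances between the symbols and their pieces add up to at most $\delta N$, and $|\y|\le2N$.

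In each segment, the product of the scores of the true symbols equals $W_\ell$, which is at least the term given by this alignment. We have $-\log\varphi(j)\le\log(s+1)+(j/s)\log e$, and $\log(|\y|+1)\le\ell$ for large $\ell$. Thus, the average of $\log f$ over all true symbols is at least
$$
-\log V-\lambda\delta s-\log(s+1)-2\log e-1\ \ge\ \gamma .
$$

Fix a layer, and compute its scores from the true preceding symbols. The layer contains an independent uniform position of each block. By~\eqref{eq:score} and Hoeffding's inequality, the product of the scores of the true word is below $2^{B(\gamma-1)}$ with probability $e^{-\Omega(B)}$. For any other word, the product has expectation at most $1$. By Markov's inequality and a union bound, some other word reaches $2^{B(\gamma-1)}$ with probability at most $2^{-B}$. For large $c'$, the sum of these probabilities over all layers is at most $1/N$.

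\emph{Complexity:} The codebooks have size $\poly(N)$, since $B=\mathcal{O}(\log N)$. The rational numbers $W_i$ are computed exactly in polynomial time by dynamic programming over $j_i$.

\emph{Optimality:} Fix any $s$, and view $\ed$ as a distortion measure between the symbols and the strings of length at most $2s$. For a distribution $P$ on the symbols and $D>0$, the rate--distortion function is~\cite{Bla}
$$
R(P,D)=\sup_{\lambda\ge0}\Big(-\lambda D-\max_Q\sum_{\z}P(\z)\log\sum_{\y}Q(\y)2^{-\lambda\,\ed(\z,\y)}\Big).
$$
By the minimax theorem, for every $\lambda$ there is a distribution $Q$ for which the inner sum is at least $v_s(\lambda)$ for all $\z$. Therefore, $R(P,\delta s)\le sC_s(\delta)$ for every $P$.

The type covering lemma~\cite{CK} states that the sequences of $N'$ symbols with empirical distribution $P$ can be covered, within average distortion $D$, by $2^{N'(R(P,D)+o(1))}$ sequences, uniformly in $P$. Take $N':=\lfloor N/s\rfloor$ and leave the remaining bits unchanged. There are polynomially many empirical distributions, so an adversary with $\delta N$ edits can map all strings of length $N$ into a set of size $2^{N(C_s(\delta)+o(1))}$. As in Proposition~\ref{pr:converse}, the probability of correct decoding tends to zero at every rate above $C_s(\delta)$. Since $s$ was arbitrary, Theorem~\ref{th:edit} follows.

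\section{Conclusion}\label{sec4}
We have reduced adversarial deletions to random substitutions at essentially the same noise rate. This gives explicit keyed codes that approach the capacity $1-h(\delta)$ with a polynomial gap in near-linear time, and that have asymptotically optimal redundancy for deletions localized in any window of length $\omega(\log N)$. The same layering achieves capacity for edit errors in polynomial time.

Several questions remain open. Against an unbounded adversary, our key has linear length. Removing it would call for efficient list decoding up to capacity, which is open for binary codes even under substitutions. It would also be interesting to evaluate $C_{\text{edit}}(\delta)$ and to approach it with complexity polynomial in $1/\eps$. Finally, our results leave the optimal redundancy of zero-error deletion codes undetermined.

\end{document}
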